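# Mod p cohomology of inner forms of GLₙ and of Morava stabilizer groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F/\mathbb Q_p$ have degree $d$, residue field $\mathbb F_q$ and uniformizer $\varpi$. Put $m=[F(\mu_p):F]$. Let $G_{n,r}$ be the unit group of the central simple $F$-algebra of degree $n$ and invariant $r/n$. Group cohomology is continuous, and $P(G)=\sum_i\dim H^i(G,\mathbb F_p)\,t^i$. For $F=\mathbb Q_p$, the maximal compact subgroup $\mathbb S_n$ of $G_{n,1}$ is the Morava stabilizer group of height $n$.

**Previous results.** Kang and Salch [KS] computed $P(\mathbb S_n)$ for $p\gg n$. Dotto and Le Hung [DL] extended this to $p>n+1$, and also treated $GL_n(\mathcal O_F)$ for $F$ unramified and $p>n+1$. Their Lie algebra methods do not reach the case $p-1\mid n$, where $\mathbb S_n$ has $p$-torsion. In that case there are computations for $n\le2$ [R, Hen, BB+], and a description in large degrees through centralizers [Hen]. I know of no complete computation with $p-1\mid n$ and $n\ge3$.

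Let $D$ be a central division algebra over $F$ of degree $n\geq 2$, other than the quaternions over $\mathbb Q_2$. Prasad and Raghunathan [PR] proved that $H^2(SL_1(D),\mathbb R/\mathbb Z)$ is a cyclic $p$-group of order at least $|\mu_{p^\infty}(F)|$. They conjectured equality. Ershov [E] gave an upper bound for $p\ge5$. He determined the group when $F$ is cyclotomic, $p\ge19$ and $n$ is not a power of $p$.

**New results.** Put
$$B_n=(1+t)\prod_{i=1}^n(1+t^{2i-1})^d\prod_{\substack{1\le i\le n\\ m\mid i}}\frac{1+t^{2i-1}}{1-t^{2i}}\prod_{\substack{1\le i<n\\ m\mid i}}\frac{1+t^{2i+1}}{1-t^{2i}} .$$
A *type* for $(n,r)$ is a sequence $\nu=((n_1,r_1),\dots,(n_s,r_s))$ of pairs of integers with sum $(n,r)$, with $n_i>0$ and $r_1/n_1>\dots>r_s/n_s$. Put
$$c(\nu)=\sum_{i<j}\big(2(r_in_j-r_jn_i)+d\,n_in_j\big).$$

**Theorem A.** If $n\le m$, then $P(G_{n,r})=B_n$. If $m\mid n$, then
$$B_n=\sum_\nu t^{c(\nu)}\prod_iP(G_{n_i,r_i}),$$
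where $\nu$ runs over the types with all $n_i$ divisible by $m$.

The term $s=1$ is $P(G_{n,r})$, so the formula determines it recursively. There is no condition on ramification. If $\mu_p\subset F$, for example if $p=2$, every inner form of every $GL_n$ is covered. In that case the recursion is that of Atiyah and Bott [AB] for a Riemann surface of genus $1+d/2$.

**Theorem B.** If $F=\mathbb Q_p$ and $p-1\mid n$, then $P(\mathbb S_n)=P(G_{n,1})/(1+t)$.

This gives $P(\mathbb S_n)$ whenever $\mathbb S_n$ has $p$-torsion, in particular at all heights for $p=2$. For example:

| $(p,n)$ | $P(\mathbb S_n)$ |
|---|---|
| $(p,p-1)$ | $\frac{1+t^{2p-3}}{1-t^{2p-2}}\prod_{i=1}^{p-1}(1+t^{2i-1})$ |
| $(2,3)$ | $\frac{1+t}{1-t}(1+t^2+3t^3+2t^4+3t^5+t^6+t^8)$ |
| $(3,4)$ | $\frac{(1+t)(1+t^3)^2}{1-t^4}(1+t^4+2t^5+2t^7+t^8+t^{12})$ |

**Theorem C (the Prasad–Raghunathan conjecture).** If $D$ has degree $n\ge2$ and is not the quaternion algebra over $\mathbb Q_p$, then $H^2(SL_1(D),\mathbb R/\mathbb Z)\cong\mu_{p^\infty}(F)$.

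These results come from the stack $\mathcal B=\mathcal B_{n,r}$ of bundles of rank $n$ and degree $r$ on the Fargues–Fontaine curve.

**Theorem D.** For all $F,n,r$, the Poincaré series of $H^*(\mathcal B,\mathbb F_p)$ is $B_n$.

I do not determine $P(G_{n,r})$ when $n>m$ and $m\nmid n$, nor the ring structures.

**Method.** Orlik [O, Lemma 13, Proposition 15] filters by Bruhat strata. Each stratum contributes the cohomology of a Levi subgroup twisted by a modulus character. He discards a term whenever $\gamma-1$ is invertible on it for some central element $\gamma$.

We apply this scheme to the Harder–Narasimhan strata of $\mathcal B$, and use central elements twice. They kill modulus characters, as in [O]. They also kill the error terms by which smooth base change and homotopy invariance fail for $p$-torsion coefficients.

The Euler class argument is adapted from [AB], and the use of matrix divisors from [BGL]. Analogous twists occur in [HI] for $\ell\ne p$ and in [Hey]. Banach–Colmez spaces are applied to Morava stabilizer groups, with other coefficients, in [BM+].

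## 2. Conventions

Fix a complete algebraically closed nonarchimedean field $C/\overline{\mathbb F}_q$. All v-stacks are over $*=\operatorname{Spd}C$, and $X_S$ is the Fargues–Fontaine curve for $F$. Coefficients are in a finite field $\Lambda$ of characteristic $p$, by default $\mathbb F_p$. The character $\varepsilon(x)=N_{F/\mathbb Q_p}(x)\,|N_{F/\mathbb Q_p}(x)|_p \bmod p$ of $F^\times$ has order $m$, by local class field theory.

**Cohomology.** We use v-cohomology. On $[*/G]$ it is continuous group cohomology. On locally spatial diamonds it is étale cohomology, and it takes cofiltered limits of spatial diamonds to colimits [S, 14.7–14.9]. Hence the stalks of a qcqs pushforward are the cohomology of the geometric fibres. These facts hold for $p$-torsion sheaves.

A *space* is a locally spatial diamond $Y$ partially proper over $*$. Its maximal Hausdorff quotient $[Y]$ is locally compact, and compact subsets of $[Y]$ have spatial preimages. Topological terms refer to $[Y]$, to which we push forward complexes of sheaves. For a map $f$ of spaces put $Rf_!=\operatorname{colim}_W Rf_*j_{W!}j_W^*$, over relatively compact open sets $W$. By the above, $R\Gamma_c\circ Rf_!=R\Gamma_c$, and the stalks of $Rf_!$ are given by $R\Gamma_c$ of the geometric fibres.

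**Bundles.** We use the following from [FS, II.2, II.3, III].

- The sheaf of sections $BC(\mathcal V)$ of a bundle on $X_S$ is locally spatial and partially proper over $S$. So is $BC(\mathcal V[1])=H^1(\mathcal V)$ if $\mathcal V$ has negative slopes.
- For $S$ affinoid, $BC(\mathcal V)$ has a quasicompact open $K\supset\varpi K$ such that $\bigcup\varpi^{-j}K$ is everything and $\bigcap\varpi^jK$ is the zero section.
- $BC(\mathcal O(1))$ is the perfectoid open unit disc $\mathbb D$. For bundles with nonnegative slopes, classes in $H^1$ vanish v-locally.
- The space $\mathrm{Div}^k=(\mathrm{Div}^1)^k/\mathfrak S_k$ of effective divisors of degree $k$ is proper.
- The Harder–Narasimhan polygon is semicontinuous, and the semistable locus of $\mathcal B$ is $[*/G_{n,r}]$.

Order the types by the area under their polygons. This gives open substacks $[*/G_{n,r}]=U_0\subset U_1\subset\cdots$ exhausting $\mathcal B$, each adding one stratum.

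A smooth character $\chi:F^\times\to\Lambda^\times$ gives a local system on $\mathcal B$ through $\det:\mathcal B\to[*/F^\times]$. It also gives a character of $G_{n,r}$ through the reduced norm. We denote both by $\chi$.

Fix a classical point $\infty\in X_C$ and a primitive $p$-th root of unity in its residue field. Projective spaces in characteristic $0$ have their usual mod $p$ cohomology [Hu, 3.7.2]. So the fibre at $\infty$ of a family of bundles has Chern classes. Write $z(\mathcal E)$ for its top Chern class, and $z\in H^{2n}(\mathcal B)$ for that of the universal bundle.

## 3. Vanishing lemmas

The first lemma is Orlik's, in the form we need.

**Lemma 1.** Let $\gamma$ be central in a locally profinite group $L$. Let $K$ be a bounded below complex of condensed $L$-modules, such as $T\mapsto R\Gamma(Y\times T)$ for an $L$-space $Y$. If $\gamma-1$ is invertible on $K(T)$ for all profinite $T$, then $R\Gamma(L,K)=0$.

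*Proof.* The complex $R\Gamma(L,K)$ is the totalization of the $K(L^j)$, so $\gamma-1$ is invertible on it. But a central element acts as the identity on group cohomology. ∎

A homeomorphism $\gamma$ *contracts* a locally compact space $Z$ to a fixed point $o$ if, for each compact $K$ and each neighbourhood $V$ of $o$, we have $\gamma^jK\subset V$ for $j\gg0$. In Lemmas 2 and 3, $\mathcal C$ is a bounded below $\gamma$-equivariant complex of sheaves. Since $\gamma-1$ divides $\gamma^a-1$, we may replace $\gamma$ by a power in their proofs.

**Lemma 2.** If $\gamma$ contracts $Z$ to $o$, then $\gamma-1$ is invertible on the cones of $R\Gamma(Z,\mathcal C)\to\mathcal C_o$ and of $R\Gamma_{\{o\}}(Z,\mathcal C)\to R\Gamma_c(Z,\mathcal C)$.

*Proof.* We may choose a compact neighbourhood $K$ of $o$ with $\gamma K\subset K$. The two maps go from the limit to the colimit of the two-sided sequences $R\Gamma(\gamma^jK,\mathcal C)$ and $R\Gamma_{\gamma^{-j}K}(Z,\mathcal C)$.

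Using $\gamma$, identify each sequence with the iteration of a single endomorphism $u$. Then $\gamma$ acts on the limit and colimit as $u^{\pm1}$. Taking the fibre of $1-u$ commutes with both, and $u$ is invertible on this fibre. ∎

The same proof shows that $\varpi^a-1$ is invertible on the cone of $R\Gamma(BC(\mathcal V))\to R\Gamma(S)$, for $a>0$ and $S$ affinoid.

The next lemma is a form of hyperbolic localization, proved as in Conley index theory.

**Lemma 3.** Let $f:Y\to M$ be a $\gamma$-equivariant map of locally compact Hausdorff spaces, with an equivariant section $\sigma$. Assume:

1. $\gamma^{-1}$ contracts $M$ to a point $0$;
2. $\gamma$ contracts $Z=f^{-1}(0)$ to $o=\sigma(0)$;
3. if $\gamma^{-j}y\to o$, then $y\in W:=\sigma(M)$.

If $\mathcal C|_W=0$, then $\gamma-1$ is invertible on $R\Gamma_Z(Y,\mathcal C)$.

*Proof.* Suppose $y$ has relatively compact backward orbit. Its limit set is a compact invariant subset of $Z$, hence is $\{o\}$, so $y\in W$. This conclusion persists for powers of $\gamma$.

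After passing to a power, choose relatively compact open neighbourhoods $N$ of $o$ and $B$ of $0$ with $\gamma(\bar N\cap Z)\subset N$ and $\gamma^{-1}\bar B\subset B$. Replace $B$ by $\gamma^{-j}B$ with $j$ large. By compactness, $V=N\cap f^{-1}B$ then satisfies
$$y\in V,\quad f(\gamma y)\in B\quad\Longrightarrow\quad\gamma y\in V.\tag{1}$$
So every orbit meets $V$ in an interval. The same holds for the sets $V_i=\bigcap_{|j|\le i}\gamma^jV$. They form a neighbourhood basis of $o$, because only $o$ has relatively compact orbit.

The group $\gamma^{\mathbb Z}$ acts freely and properly on $Y\setminus Z$. Let $\Omega_i$ be the image of $V_i\setminus Z$ in the quotient. It contains the compact set $W'=(W\setminus o)/\gamma^{\mathbb Z}$.

By (1), the last point in $V$ of an orbit belonging to $\Omega_i$ lies in the compact set $\bigcap_{j=0}^{2i}\gamma^j\bar V\setminus f^{-1}(\gamma^{-1}B)$. These sets decrease to a subset of $W\setminus o$. So the $\Omega_i$ form a neighbourhood basis of $W'$, and $\operatorname{colim}R\Gamma(\Omega_i,\mathcal C)=0$.

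Since intervals are contractible, there are triangles
$$R\Gamma(\Omega_i,\mathcal C)\to R\Gamma(V_i\setminus Z,\mathcal C)\xrightarrow{1-\gamma}R\Gamma((V_i\cap\gamma^{-1}V_i)\setminus Z,\mathcal C).$$
Pass to the colimit and use $\mathcal C_o=0$. We find that $\gamma-1$ is invertible on the stalk at $o$ of $\iota^!\mathcal C$, where $\iota:Z\to Y$ is the inclusion. Now apply Lemma 2 to $\iota^!\mathcal C$. ∎

**Lemma 4.** Let an elementary abelian $p$-group $A$ act on a space $Y$. Let $\theta\in H^{>0}(A)$ be homogeneous and restrict to zero on the stabilizer of every geometric point. Then $\theta$ acts locally nilpotently on $H^*_{A,c}(Y):=H^*(A,R\Gamma_c(Y))$.

*Proof.* It suffices to show that $\theta$ is nilpotent in $H_A^*(K)$ for every compact invariant $K$. By continuity and a finite covering argument, we may take $K$ to be the orbit of one point $y\in[Y]$.

The fibre over $y$ has the same cohomology as its rank one point, as one sees on stalks. That point is $\operatorname{Spa}(C')/\Gamma$, with $C'$ algebraically closed and $\Gamma$ profinite acting faithfully [S, 21.9]. So $H_A^*(K)=H^*(\tilde\Gamma)$, where $\tilde\Gamma$ is an extension of $\mathrm{Stab}_A(y)$ by $\Gamma$ and acts on $C'$.

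By the Artin–Schreier theorem, elements of order $p$ act trivially on $C'$. They therefore map into the stabilizer $A'$ of the geometric point. By compactness, all elements of order $p$ in some finite quotient of $\tilde\Gamma$ also map into $A'$. On that quotient $\theta$ vanishes on all elementary abelian subgroups, so it is nilpotent by Quillen's theorem [Q]. ∎

Let $L$ be a product of groups $G_{n_i,r_i}$. It acts on its extended building, which is contractible, with finitely many orbits of cells and compact open stabilizers. So its cohomology with coefficients in characters is finite in each degree and satisfies the Künneth formula.

**Lemma 5.** Let $e,\rho\in H^*(L)$ be homogeneous. If $e$ divides a power of $\rho$ on every elementary abelian $p$-subgroup, then $e$ divides a power of $\rho$.

*Proof.* A compact $p$-adic Lie group has finitely many conjugacy classes of such subgroups, and a class vanishing on all of them is nilpotent [Q, §13]. A class on $L$ vanishing on all cell stabilizers is nilpotent. So some finite product of restrictions $H^*(L)\to\prod H^*(A)$ has nil kernel.

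This map is finite, since each $H^*(A)$ is finite over the Chern classes of a faithful representation. By lying over, every prime of $H^{\rm ev}(L)$ containing $e^2$ contains $\rho^2$. ∎

## 4. The contribution of a stratum

For the affine line over a characteristic $0$ untilt of a geometric point, $R\Gamma_c(\mathbb A^1,\mathbb Z/p^a)=\mathbb Z/p^a(-1)[-2]$. This follows by comparing $\mathbb P^1$ with its point at infinity. Affine transformations act trivially on it, since they are generated by divisible groups. Hence
$$Rf_!\,\mathbb Z/p^a=\mathbb Z/p^a(-1)[-2]\tag{2}$$
for a torsor $f$ under a line bundle on an untilt of the base. Indeed, $f$ is trivial over a strictly totally disconnected cover, and the resulting isomorphism is independent of the trivialization.

**Lemma 6.** Let $\mathcal V$ be a bundle on $X_C$ with negative slopes, rank $h$ and degree $-k$. Then $H_c^*(BC(\mathcal V[1]))$ is a line in degree $2k+dh$, unchanged by base change to any geometric point. Scalars act on it by $\varepsilon^{\pm h}$, with a universal sign.

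*Proof.* Each stable summand of $\mathcal V$ is the pushforward of a negative line bundle from the curve of an unramified extension of $F$. So $\mathcal V$ embeds in $\mathcal O^h$, with cokernel a sum of $k$ skyscrapers of length one. Thus $BC(\mathcal V[1])=\mathbb A/F^h$, where $\mathbb A$ is a product of $k$ affine lines.

For a lattice $K\subset F^h$ let $\pi_K:\mathbb A/K\to\mathbb A/F^h$ be the projection. As $K$ grows, the trace maps give $\operatorname{colim}\pi_{K!}\mathbb F_p=\mathbb F_p$. Therefore
$$H_c^*(\mathbb A/F^h)=\operatorname{colim}_KH^{*-2k}(K),$$
along corestrictions. For $K\subset pK'$, corestriction is bijective in degree $dh$ and zero in lower degrees. What remains is the orientation line of the $\mathbb Q_p$-space $F^h$. On it, $g$ acts by $(\det g\,|\det g|_p)^{\pm1}$. ∎

Translations act trivially on this line, again by divisibility. So for a torsor $f$ under $BC(\mathcal V[1])$ which is trivial over affinoids, $Rf_!\mathbb F_p$ is constant with this value.

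Let $\nu$ be the type of $U_\lambda\setminus U_{\lambda-1}$. Let $\mathcal E_i$ be semistable of rank $n_i$ and degree $r_i$, and let $L=\prod G_{n_i,r_i}$. The bundle $\bigoplus\mathcal E_i$ defines a map $[*/L]\to U_\lambda$.

**Proposition 7.** There is $\eta\in\{\varepsilon,\varepsilon^{-1}\}$, independent of $\nu$, and an $H^*(\mathcal B)$-linear isomorphism
$$H^*(U_\lambda,U_{\lambda-1};\chi)\cong H^{*-c(\nu)}(L,\chi\delta_\nu),$$
where
$$\delta_\nu(g)=\prod_i\eta(\operatorname{Nrd}g_i)^{b_i},\qquad b_i=\sum_{j<i}n_j-\sum_{j>i}n_j.$$

*Proof.* **The chart.** Let $M$ classify bundles $\mathcal E$ with an increasing filtration $\mathcal F_\bullet$ whose successive quotients are identified with $\mathcal E_s,\dots,\mathcal E_1$. It is an $L$-equivariant tower of torsors under the groups $BC(\mathcal E_i^\vee\otimes\mathcal E_j[1])$, $i<j$, and these torsors are trivial over affinoids. Let $0\in M$ be the split extension.

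Put $\gamma=(\varpi^{Nr_i/n_i})_i\in L$, with $N>0$ so divisible that $\gamma$ is defined and is killed by all characters $L\to\Lambda^\times$. We use two facts from [FS, V.3.6 and its proof, V.3.7]:

- $\gamma^{-1}$ contracts $M$ to $0$;
- $[M/L]\to\mathcal B$ is partially proper, representable in locally spatial diamonds, and $\ell$-cohomologically smooth, hence universally open.

So $[M/L]$ is a v-cover of an open neighbourhood $U\subset U_\lambda$ of the stratum. If $\mathcal E$ has type $\nu$, its Harder–Narasimhan filtration splits $\mathcal F_\bullet$. Thus the preimage of the stratum in $M$ is $0$.

**The Čech nerve.** Its terms are $[Y_k/L]$. Here $Y_k\to M$ classifies $k$ further filtrations of $\mathcal E$, with semistable quotients of the same ranks and degrees. Let $\sigma$ be the diagonal section. We verify the hypotheses of Lemma 3.

The fibre $Z$ over $0$ is the $k$-th power of the unipotent group $1+\bigoplus_{i<j}BC(\mathcal E_j^\vee\otimes\mathcal E_i)$. Conjugation by $\gamma$ contracts it.

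Suppose $\gamma^{-j}y\to o$. Let $\mathcal F'_a$ be a step, of rank $h$, of one of the further filtrations. We must show that $\mathcal F'_a=\mathcal F_a$ at $y$.

Let $\tilde Y\to Y_k$ be the $F^\times$-torsor of isomorphisms $\det\mathcal F_a\cong\det\mathcal F'_a$. The element $\gamma$ fixes its fibre over $o$ pointwise, and $\tilde Y/\mathcal O_F^\times\to Y_k$ is a covering space. So $y$ has a lift $\tilde y$ with relatively compact backward orbit.

On $\tilde Y$ we have the Plücker section $v$ of $(\det\mathcal F_a)^{-1}\otimes\bigwedge^h\mathcal E$. The filtration $\mathcal F_\bullet$ induces an increasing filtration of this bundle. Its quotients are constant bundles $\mathcal W_w$, $w\ge0$, on which $\gamma$ acts by $\varpi^w$. The step $w=0$ is the line defined by $\mathcal F_a$.

Let $w$ be minimal such that $v(\tilde y)$ lies in step $w$. The closed invariant locus where $v$ lies in step $w$ maps equivariantly to $BC(\mathcal W_w)$. The image of $\tilde y$ is nonzero, and its multiples by $\varpi^{-jw}$, $j\geq 0$, stay in a compact set. So $w=0$, as required.

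Now apply Lemma 3 to the extension by zero of $\Lambda$ from $(Y_k\setminus\sigma M)\times T$, pushed forward to $[Y_k]$, for each profinite $T$. By Lemma 1,
$$\sigma^*:R\Gamma_Z([Y_k/L],\chi)\to R\Gamma_{\{0\}}([M/L],\chi)$$
is an isomorphism for every $k$. Excision and descent give
$$R\Gamma(U_\lambda,U_{\lambda-1};\chi)=R\Gamma_{\{0\}}([M/L],\chi).$$

**Compact supports.** By Lemmas 2 and 1, the right side equals $R\Gamma(L,\chi\otimes R\Gamma_c(M))$. The same lemmas give $H^*([M/L])=H^*(L)$, which yields the asserted linearity. By Lemma 6, $H_c^*(M)$ is a line in degree $c(\nu)$. It is the tensor product of the lines attached to the bundles $\mathcal E_i^\vee\otimes\mathcal E_j$.

To find the action of $L$, let $F'\subset\operatorname{End}\mathcal E_i$ be a field of degree $n_i$. Then $\mathcal E_i^\vee\otimes\mathcal E_j$ is a bundle of rank $n_j$ on the curve for $F'$. By Lemma 6 over $F'$, an element $g\in F'^\times$ acts on its line by $\varepsilon(\operatorname{Nrd}g)^{\mp n_j}$. Likewise a maximal subfield of $\operatorname{End}\mathcal E_j$ acts by $\varepsilon(\operatorname{Nrd}g)^{\pm n_i}$.

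Characters of $G_{n_i,r_i}$ factor through Nrd, and the norms from extensions of degree $n_i$ generate $F^\times$. This gives $\delta_\nu$. ∎

Since $c(\nu)\to\infty$, we have $H^i(\mathcal B,\chi)=H^i(U_\lambda,\chi)$ for $\lambda\gg i$.

**Lemma 8.** Suppose that $\delta_\nu=1$, and that each $z_i=z(\mathcal E_i)$ is a non-zero-divisor in $H^*(G_{n_i,r_i})$. Then $H^*(U_\lambda,U_{\lambda-1})\to H^*(U_\lambda)$ is injective, and stays injective modulo $z$.

*Proof.* The source is free of rank one over $H^*(L)$. Its map to $H^*(L)$, through $H^*(U_\lambda)$, is multiplication by a class $e$. It suffices to show that $e$ is a non-zero-divisor on $H^*(L)$ and on $H^*(L)/z$.

Put $\rho_{ij}=z(\mathcal E_i^\vee\otimes\mathcal E_j)$ and $\rho=\prod_{i<j}\rho_{ij}$. Let $A\subset L$ be elementary abelian, and let $A'\subset A$ fix a nonzero geometric point of $M$. The first nonzero coordinate of that point in the tower is an $A'$-invariant class in some $H^1(\mathcal E_i^\vee\otimes\mathcal E_j)$. So that bundle has a nonzero summand on which $A'$ acts trivially, and $\rho|_{A'}=0$.

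By Lemma 4 for $M\setminus0$, a power of $\rho$ lies in the image of $H^*_{A,c}(M)\to H^*(A)$. This image is the ideal generated by $e$. By Lemma 5, $e$ divides a power of $\rho$ in $H^*(L)$.

Since $z=\prod z_l$, the module $H^*(L)/z$ is filtered by shifts of the modules $H^*(L)/z_l$. So it remains to show that $\rho_{ij}$ acts injectively on these and on $H^*(L)$. One of $i,j$ differs from $l$, say $j$. Filter by the degree in the $i$-th Künneth factor. On the associated graded module, $\rho_{ij}$ acts as $\pm z_j^{n_i}$, which is injective. ∎

## 5. Spaces of divisors

A character $\psi:\mathrm{Gal}_F\to\Lambda^\times$ defines a local system on $\mathrm{Div}^1$. Write $h^i=\dim H^i(F,\psi)$, and write $\Gamma^k$ for the functor of symmetric tensors. The following is an analogue of Deligne's symmetric Künneth formula (SGA 4, XVII, 5.5).

**Proposition 9.** Let $\pi:(\mathrm{Div}^1)^k\to\prod_i\mathrm{Div}^{k_i}$ be the quotient by $\mathfrak S=\prod\mathfrak S_{k_i}$. If $\mathcal G$ is a sheaf with $\pi^*\mathcal G\cong\boxtimes_i\psi_i^{\boxtimes k_i}$, then
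$$R\Gamma(\mathcal G)=\bigotimes_i\Gamma^{k_i}C^\bullet(\mathrm{Gal}_F,\psi_i),$$
where $C^\bullet$ is the cosimplicial module of continuous cochains. In particular the Künneth formula holds. For a single factor,
$$\sum_ku^kP(\mathrm{Div}^k,\psi)=\frac{(1+ut)^{h^1}}{(1-u)^{h^0}(1-ut^2)^{h^2}}.\tag{3}$$

*Proof.* Let $Y\to\mathrm{Div}^1$ be the $\mathrm{Gal}_F$-torsor obtained from $\operatorname{Spd}\widehat{\overline F}/\varphi^{\mathbb Z}$ by base change to $C$. We first show that $R\Gamma(Y^l,\Lambda)=\Lambda$ for all $l$. This is a form of Drinfeld's lemma.

By Leray it suffices to treat the base change of $Y$ to a geometric point $S=\operatorname{Spa}(C',C'^+)$. By tilting, this is the limit of the diamonds $(S\times\operatorname{Spd}K)/\varphi_K$, where $K=\mathbb F_{q'}((x))$ runs over the finite separable extensions of a Laurent series field over $\mathbb F_q$. Absolute Frobenius acts trivially on étale cohomology, so we may replace $\varphi_K$ by $\varphi_S$.

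Now $S\times\operatorname{Spd}K$ is a punctured open disc over $C'\otimes\mathbb F_{q'}$, which has no higher coherent cohomology. On its ring of functions, $\varphi_S-1$ is surjective with kernel $K$. This is seen coefficientwise, because $a^q-a=b$ always has a solution with $|a|\le|b|$. By Artin–Schreier theory, the quotient has the Galois cohomology of $K$. The colimit over $K$ is $\Lambda$.

Next, for any profinite $\mathfrak S$-set $T$,
$$C(T,\Lambda)^{\mathfrak S}=R\lim_{\mathfrak S/H}C(T^H,\Lambda),\tag{4}$$
with the limit over the orbit category. For a single orbit, the diagram on the right is injective with limit $\Lambda$. The general case follows by sums and filtered colimits.

Let $\mathcal A_i^\bullet$ be the Čech resolution of $\psi_i$ for the cover $Y$. Put $\mathcal K^j=(\pi_*\boxtimes_i(\mathcal A_i^j)^{\boxtimes k_i})^{\mathfrak S}$. Then $\mathcal K^j\cong(g_*\Lambda)^{\mathfrak S}$ for the map $g:(Y\times\mathrm{Gal}_F^j)^k\to\prod\mathrm{Div}^{k_i}$, which has profinite fibres.

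The fixed locus of any $H\subset\mathfrak S$ in the source of $g$ is a power of $Y\times\mathrm{Gal}_F^j$. Apply (4) on stalks, then the acyclicity of $Y^l$, then (4) again. This gives
$$R\Gamma(\mathcal K^j)=\bigotimes_i\Gamma^{k_i}C^j(\mathrm{Gal}_F,\psi_i).$$

The functors $\Gamma^a$ preserve cosimplicial homotopy equivalences. So, by looking at stalks, $\mathcal K^\bullet$ resolves $(\pi_*\boxtimes\psi_i^{\boxtimes k_i})^{\mathfrak S}$. This sheaf is $\mathcal G$. Indeed, the two $\mathfrak S$-structures on $\pi^*\mathcal G$ differ by a character, and both are trivial at a diagonal point.

Finally, $\Gamma^*$ takes sums to tensor products. Décalage [I, I.4.3.2] gives $\Gamma^k(V[-1])=\bigwedge^kV[-k]$ and $\Gamma^k(V[-2])=\mathrm{Sym}^kV[-2k]$. This proves (3). ∎

## 6. The cohomology of $\mathcal B$

Let $\mathcal E_0=\mathcal L_1\oplus\dots\oplus\mathcal L_n$ be a sum of line bundles on $X_C$, with $k=r-\deg\mathcal E_0\ge0$. Let $Q=Q(\mathcal E_0)$ classify bundles $\mathcal E\in\mathcal B$ with a map $\phi=(\phi_i):\mathcal E_0\to\mathcal E$ that is injective on geometric fibres.

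By Beauville–Laszlo gluing, $Q$ is a Schubert variety in the Beilinson–Drinfeld Grassmannian over $\mathrm{Div}^k$. It is therefore a proper space [FS, VI.2].

### 6.1 Approximation over a bounded open substack

**Lemma 10.** Let $\Sigma_1,\dots,\Sigma_c\subset\mathbb D(C)$ meet each closed subdisc in a compact set. Let $S$ be a small v-sheaf, and let $Z\subset\mathbb D^c\times S$ be a closed subset of $\prod\Sigma_l\times S$. Then $H^i_Z(\mathbb D^c\times S,\Lambda)=0$ for $i<c$.

*Proof.* By descent we may take $S$ perfectoid. By Artin–Schreier theory it suffices to show that the local cohomology sheaves of $\mathcal O$ along $\prod\Sigma_l\times S$ vanish in degrees $<c$. We compute on neighbourhoods $\prod\mathbb B_l\times S'$, with $\mathbb B_l$ closed discs and $S'$ affinoid.

The set $\mathbb B_l\setminus\Sigma_l$ is an increasing union of affinoids $\mathbb B'_l$, each obtained by removing finitely many small open discs. The local cohomology is the derived limit of the Čech complexes
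$$\mathcal O(S')\,\hat\otimes\,\widehat{\bigotimes}_l\big[\mathcal O(\mathbb B_l)\to\mathcal O(\mathbb B'_l)\big].$$
Each arrow is an isometry of Banach spaces of countable type, hence a split injection. So each complex has cohomology only in degree $c$. ∎

**Proposition 11.** Fix $\lambda$ and $i$. If all $\deg\mathcal L_j$ are sufficiently negative, then $H^i(U_\lambda,\chi)\to H^i(Q|_{U_\lambda},\chi)$ is bijective.

*Proof.* Let $\mathcal H\to U_\lambda$ classify all maps $\phi:\mathcal E_0\to\mathcal E$. Choose $a>0$ with $\chi(\varpi^a)=1$. Scaling $\phi$ by $\varpi^a$ is isomorphic to the identity of $\mathcal H$, through a central automorphism of $\mathcal E$. So it acts trivially on cohomology. By the remark after Lemma 2 and descent, $\varpi^a-1$ is invertible on the cohomology relative to the zero section. Hence $H^*(\mathcal H,\chi)=H^*(U_\lambda,\chi)$.

Let $\mathcal H_j\subset\mathcal H$ be the open locus where $\phi_1\wedge\dots\wedge\phi_j\ne0$. Thus $\mathcal H_0=\mathcal H$ and $\mathcal H_n=Q|_{U_\lambda}$. Put $c=i+2$. We show that the cohomology of $\mathcal H_{j-1}$ with supports in $Z=\mathcal H_{j-1}\setminus\mathcal H_j$ vanishes in degrees $<c$.

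The stack $\mathcal H_{j-1}$ is $BC(\mathcal V)$, with $\mathcal V=\mathcal L_j^{-1}\otimes\mathcal E$, over the stack classifying $\mathcal E$ and the other components of $\phi$. We work v-locally on this base.

Choose distinct classical points $x_1,\dots,x_c\in X_C$ at which $\phi_1\wedge\dots\wedge\phi_{j-1}$ does not vanish. Choose rank one quotients of the $\mathcal E|_{x_l}$ killing $\phi_1,\dots,\phi_{j-1}$. They give a surjection $\mathcal V\to\bigoplus\mathcal O_{x_l}$ that kills the sections in $Z$.

Its kernel $\mathcal V'$ contains $\mathcal V(-\sum x_l)$. So $\mathcal V'$ has slopes $>1$ once $\deg\mathcal L_j$ is sufficiently negative. The evaluation maps $\mathcal O(1)\to\mathcal O_{x_l}$ then lift locally to $\mathcal V$, giving an exact sequence
$$0\to\mathcal O^c\to\mathcal O(1)^c\oplus\mathcal V'\to\mathcal V\to0.$$
Thus $\mathbb D^c\times BC(\mathcal V')\to BC(\mathcal V)$ is an $F^c$-torsor. The preimage of $Z$ lies over $\prod\Sigma_l$, where $\Sigma_l\cong F$ consists of the sections of $\mathcal O(1)$ vanishing at $x_l$. Apply Lemma 10 to each term of the Čech nerve. ∎

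### 6.2 Cells

At a geometric point of $Q$, let $\mathcal E^i$ be the saturation of $\phi(\mathcal L_1\oplus\dots\oplus\mathcal L_i)$. Then $\mathcal E^i/\mathcal E^{i-1}=\mathcal L_i(\Delta_i)$ for effective divisors $\Delta_i$. Their degrees $k_i$ add up to $k$. The sum $\Delta_1+\dots+\Delta_i$ is the zero divisor of $\phi_1\wedge\dots\wedge\phi_i$.

The divisors of degree $j$ on which this section vanishes form a closed subspace of $Q\times\mathrm{Div}^j$, proper over $Q$. So $k_1+\dots+k_i$ is upper semicontinuous, and the loci $Q_{\mathbf k}$ of given $\mathbf k=(k_i)$ stratify $Q$.

Over $Q_{\mathbf k}$ the zero divisors exist in families, since a proper map that is bijective on geometric points is an isomorphism [S, 12.5]. Dividing the sections by these divisors gives the Plücker coordinates of subbundles $\mathcal E^i$.

Given $\mathcal E^{i-1}$ and $\Delta_i$, the choices of $\mathcal E^i$ form the group
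$$\operatorname{Ext}^1(\mathcal L_i(\Delta_i)/\mathcal L_i,\mathcal E^{i-1})=H^0(\Delta_i,\mathcal L_i^{-1}\otimes\mathcal E^{i-1}).$$
So after pullback to $(\mathrm{Div}^1)^k$, the map $Q_{\mathbf k}\to\prod\mathrm{Div}^{k_i}$ is a tower of torsors under line bundles on untilts. There are $i-1$ of them for each point of $\Delta_i$.

By Lubin–Tate theory [FS, II.2], $\chi$ pulls back along $\Delta\mapsto\mathcal O(\Delta)$ to a Galois character $\tilde\chi$ on $\mathrm{Div}^1$. So (2) and Proposition 9 give
$$R\Gamma_c(Q_{\mathbf k},\chi)=\bigotimes_{i=1}^nR\Gamma(\mathrm{Div}^{k_i},\tilde\chi(1-i))[-2(i-1)k_i].\tag{5}$$

### 6.3 Stabilization

Start with all $\mathcal L_i$ equal, and twist $\mathcal L_1,\dots,\mathcal L_n,\mathcal L_1,\dots$ in turn by $\mathcal O(-\infty)$. This gives closed embeddings $Q_0\subset Q_1\subset\cdots$ over $\mathcal B$.

**Proposition 12.** For fixed $i$ and $N\gg0$, the map $H^i(\mathcal B,\chi)\to H^i(Q_N,\chi)$ is bijective.

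*Proof.* For $n=1$ this is Proposition 11. It says that
$$H^i(F^\times,\chi)=H^i(\mathrm{Div}^k,\tilde\chi)\quad\text{for }k\gg i,\tag{6}$$
compatibly with adding $\infty$ to a divisor.

In general, compare $Q_N$ and $Q_{N+1}$ after numbering the line bundles so that the modified one comes first. On strata, the embedding is the base change of $\mathrm{Div}^{k_1}\to\mathrm{Div}^{k_1+1}$, where $\mathrm{Div}^{-1}=\emptyset$. By (5), only strata with $k-k_1$ bounded contribute in a bounded range of degrees. So by (6), the groups $H^i(Q_N,\chi)$ are constant from some $N_0$ on.

Choose $U_\lambda$ containing the image of $Q_{N_0}$, with $H^i(\mathcal B,\chi)=H^i(U_\lambda,\chi)$. For large $N$ consider
$$H^i(\mathcal B,\chi)\to H^i(Q_N,\chi)\to H^i(Q_N|_{U_\lambda},\chi)\to H^i(Q_{N_0},\chi).$$
The composite of the first two maps is bijective by Proposition 11. The composite of the last two is bijective by the choice of $N_0$. Hence all three maps are bijective. ∎

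The next statement contains Theorem D.

**Theorem 13.**

1. If $\chi\ne1$, then $H^*(\mathcal B,\chi)=0$.
2. $P(\mathcal B)=B_n$.
3. If $m\mid n$, then $z$ is a non-zero-divisor in $H^*(\mathcal B)$.

*Proof.* Part 1 follows from Proposition 12, (5) and (6), because $H^*(F^\times,\chi)=0$.

Write $\beta$ for the total dimension of compactly supported cohomology. The stratification gives
$$\beta(Q)\le\sum_{\mathbf k}\beta(Q_{\mathbf k}).\tag{7}$$
We prove equality when $\mathcal E_0=\mathcal L^{\oplus n}$.

First let $n=am$ and $F'=F(\mu_p)$. Write $\mathcal E_0=\mathcal L\otimes_FF'^a$. Then $A=\mu_p(F')^a$ acts on $Q$ over $\mathcal B$. A point is fixed exactly when $\mathcal E$ is stable under $F'^a$, the algebra generated by $A$. So
$$Q^A=\coprod_{k_1+\dots+k_a=k}\ \prod_j\mathrm{Div}^{k_j}_{F'}.$$
Shapiro's lemma gives $H^*(F',\mathbb F_p)=\bigoplus_{j\bmod m}H^*(F,\mathbb F_p(j))$. Together with (3) at $t=1$ and (5), this yields $\beta(Q^A)=\sum_{\mathbf k}\beta(Q_{\mathbf k})$.

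Let $R\subset H^*(A)$ be the polynomial ring generated by the Bocksteins of $H^1(A)$. Let $\theta$ be the product of its nonzero linear forms. By Lemma 4, the map $H_A^*(Q)\to H_A^*(Q^A)$ is bijective after inverting $\theta$. So $H^*_A(Q)$ has $R$-rank $\beta(Q^A)\cdot\operatorname{rk}_RH^*(A)$.

On the other hand, $R\Gamma(Q)$ is an iterated extension of $\beta(Q)$ shifts of the trivial $A$-module. Comparing ranks gives $\beta(Q^A)\le\beta(Q)$, so (7) is an equality.

It also follows that all connecting maps of this iterated extension have rank zero. Inductively their targets are free, so they vanish. Thus $H_A^*(Q)$ is free over $R$, and it embeds in $H^*(A)\otimes H^*(Q^A)$.

On $Q^A$, the fibre of $\mathcal E$ at $\infty$ has no $A$-invariants. So on each component, $z$ is a product of nonzero linear forms in $R$, plus terms of positive degree on $Q^A$. It is therefore a non-zero-divisor in $H_A^*(Q)$. By Proposition 12, every nonzero class on $\mathcal B$ is nonzero in some such $H_A^*(Q)$. This proves part 3.

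For general $n$, choose $n'\ge n$ divisible by $m$. Then $Q(\mathcal L^{\oplus n})$ is the closed union of the strata with $k_{n+1}=\dots=k_{n'}=0$ in the space $Q(\mathcal L^{\oplus n'})$ with the same $k$. By subadditivity of $\beta$, equality in (7) passes to closed unions of strata.

So the Poincaré series of $Q$ is the sum of those of its strata. Let $k\to\infty$. By (3), (5) and (6),
$$P(\mathcal B)=P(F^\times)\prod_{i=2}^n\frac{(1+t^{2i-1})^{h_i^1}}{(1-t^{2i-2})^{h_i^0}(1-t^{2i})^{h_i^2}},\qquad h_i^j=\dim H^j(F,\mathbb F_p(1-i)).$$
By Tate's duality and Euler characteristic formula:

- $h_i^0$ is $1$ if $m\mid i-1$, and $0$ otherwise;
- $h_i^2$ is $1$ if $m\mid i$, and $0$ otherwise;
- $h_i^1=d+h_i^0+h_i^2$.

Also $P(F^\times)=B_1$. The product is therefore $B_n$. ∎

## 7. Proofs of Theorems A, B and C

Say that a type with $s\ge2$ *contributes* for $\chi$ if $H^*(L,\chi\delta_\nu)\ne0$.

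**Lemma 14.** The cohomology $H^*(G_{n,r},\chi)$ vanishes unless either $\chi=1$, or $m\mid n$ and $\chi$ is a power of $\varepsilon$. For $\chi=1$:

- if $n<m$, no type contributes;
- if $m\mid n$, the contributing types are those with all $n_i$ divisible by $m$, and they have $\delta_\nu=1$.

*Proof.* We use induction on $n$. Let $\nu$ contribute. Put $\chi_i=\chi\eta^{b_i}$ and $\tau_i=\chi\eta^{2(n_1+\dots+n_i)-n}$. Then
$$\tau_{i-1}=\chi_i\eta^{-n_i},\qquad\tau_i=\chi_i\eta^{n_i}.$$
By Künneth and induction, each $\chi_i$ is a power of $\varepsilon$, and hence so is $\chi$. Moreover each block falls into one of two cases:

- $m\mid n_i$, and then $\tau_i=\tau_{i-1}$;
- $m\nmid n_i$ and $\chi_i=1$, and then $\eta^{n_i}=\tau_i=\tau_{i-1}^{-1}$.

Along the blocks of the second kind, $\eta^{n_i}$ therefore takes the values $\tau_0^{-1},\tau_0,\tau_0^{-1},\dots$.

If their number is even, then $\eta^n=1$, so $m\mid n$. If it is odd, then $\eta^n=\tau_0^{-1}=\chi^{-1}\eta^n$, so $\chi=1$. Outside the cases listed in the lemma, then, no type contributes. Proposition 7 and Theorem 13 give $H^*(G_{n,r},\chi)=H^*(\mathcal B,\chi)=0$.

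Now let $\chi=1$. If $m\mid n$, then $\tau_0=1$, so there is no block of the second kind. If $n<m$, the first block would be of the second kind, but $\chi_1=\eta^{n_1-n}\ne1$. ∎

**Proof of Theorem A.** If $n\le m$, no type contributes, so $H^*(G_{n,r})=H^*(\mathcal B)$.

For $m\mid n$, we prove by induction both the formula and the claim that $z$ is a non-zero-divisor in $H^*(G_{n,r})$. By Lemma 14, Lemma 8 and induction, the sequences
$$0\to H^*(U_\lambda,U_{\lambda-1})\to H^*(U_\lambda)\to H^*(U_{\lambda-1})\to0\tag{8}$$
are exact, and stay exact modulo $z$. Summing their Poincaré series gives the formula, by Proposition 7 and Theorem 13.

By the snake lemma, a class on $U_0$ killed by $z$ lifts to a class killed by $z$ on every $U_\lambda$. Taking $\lambda$ large gives such a class on $\mathcal B$. It is zero by Theorem 13(3). ∎

**Proof of Theorem B.** Write $G=G_{n,1}=\mathbb S_n\rtimes\mathbb Z$. Let $\Pi$ be the action of a generator of $\mathbb Z$ on the finite-dimensional spaces $H^i(\mathbb S_n)$. By the Wang sequence, it suffices to show that $\Pi=1$.

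An eigenvalue different from $1$ would give an unramified $\chi\ne1$ with $H^*(G,\chi)\ne0$. This contradicts Lemma 14, because no nontrivial power of $\varepsilon$ is unramified over $\mathbb Q_p$. So $\Pi$ is unipotent.

Let $v\in H^1(\mathcal B)$ be the valuation of the determinant. Then $v^2=0$. Call a graded module *exact* if $\ker v=\operatorname{im}v$ on it.

The module $H^*(F^\times)$ is exact. By (5) and (6), each $H_c^*(Q_{\mathbf k})$ is then exact in any fixed range of degrees, once $k$ is large. These modules filter $H^*(Q)$, by equality in (7). So $H^*(\mathcal B)$ is exact.

We deduce by induction that $H^*(G_{n,r})$ is exact whenever $m\mid n$. Indeed, the left terms of (8) are exact by Künneth. So the $v$-homology of $H^*(U_\lambda)$ does not depend on $\lambda$, and in each degree it vanishes for large $\lambda$.

On $H^i(G)$, multiplication by $v$ is the composite
$$H^i(G)\twoheadrightarrow H^i(\mathbb S_n)^\Pi\to H^i(\mathbb S_n)_\Pi\hookrightarrow H^{i+1}(G).$$
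The image of the last arrow is killed by $v$, so exactness makes the middle arrow surjective. For unipotent $\Pi$, this forces $\Pi=1$. ∎

**Proof of Theorem C.** Put $G=D^\times=G_{n,r}$ and $w=|\mu_{p^\infty}(F)|$. By the results of [PR] recalled in §1, it suffices to prove $|H^2(SL_1(D),\mathbb Q_p/\mathbb Z_p)|\le w$. For this it is enough to prove the same bound with coefficients in each $R=\mathbb Z/p^a$.

Let $J\subset F^\times$ be open of finite index. Put $G_J=\operatorname{Nrd}^{-1}(J)$ and $\mathcal M=\operatorname{Map}(F^\times/J,R)$. The composition factors of $\mathcal M$ are characters over finite fields. So our vanishing ranges and comparison isomorphisms hold for $\mathcal M$, by dévissage.

Every type with $s\ge2$ has $c(\nu)\ge2+d(n-1)\ge4$. Hence, for $Q=Q_N$ with $N$ large,
$$H^2(G_J,R)=H^2(G,\mathcal M)=H^2(\mathcal B,\mathcal M)=H^2(Q,\mathcal M).$$
By (5), only two strata of $Q$ have cohomology in degree $2$.

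The closed stratum $\mathrm{Div}^k$ gives $H^2(F^\times,\mathcal M)=H^2(J,R)$, by (6). Restricting to it also shows that the inflation $H^2(J,R)\to H^2(G_J,R)$ is injective.

The stratum $(k-1,1,0,\dots,0)$ gives $H^0(\mathrm{Div}^{k-1}\times\mathrm{Div}^1,\mathcal M(-1))$, by (2). By (6), the sections of $\mathcal M$ on a fibre $\mathrm{Div}^{k-1}$ are the constants $R\subset\mathcal M$. By connectedness, the group is therefore $H^0(F,R(-1))$, which has order at most $w$.

So the inflated classes have index at most $w$ in $H^2(G_J,R)$. They restrict to zero on $SL_1(D)$. Thus the image of $H^2(G_J,R)$ in $H^2(SL_1(D),R)$ has order at most $w$.

These images increase as $J$ shrinks, and they exhaust $H^2(SL_1(D),R)$. Indeed, by continuity any class extends to $\operatorname{Nrd}^{-1}(J_0)$ for some open $J_0\subset\mathcal O_F^\times$. It then extends to $\operatorname{Nrd}^{-1}(J_0)\times\varpi^{\mathbb Z}=G_J$, where $J=J_0\varpi^{n\mathbb Z}$. This proves the bound. ∎
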